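\documentclass[10pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{defin}[subsubsection]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
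\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{The exterior algebras that occur as Koszul homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which exterior algebras on generators of odd degrees occur as the Koszul homology of an ideal in a noetherian local ring containing $\mathbb{Q}$. Degrees $g_1\le\dots\le g_r$ occur for an ideal with $m$ generators if and only if $g_1=1$, each later degree is at most the sum of the preceding ones, and the sum of all degrees is at most $m$. The same inequalities classify the ranks of the perfect cotangent complexes of local surjections that have no terms in odd degrees greater than one. In particular, Quillen's conjecture that a perfect cotangent complex has projective dimension at most two fails in characteristic zero, already for an ideal with six generators.
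\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\ssec{Overview}

\sssec{}

Let $R$ be a noetherian local ring, let $a=(a_1,\dots,a_m)$ be a sequence in its maximal ideal, and put $S=R/(a)$. The Koszul homology $H(a;R)$ is a graded-commutative $S$-algebra, and it equals $S$ exactly when $a$ is a regular sequence. The next simplest possibility is that
$$
H(a;R)\cong\Lambda_S(z_1,\dots,z_r)
$$
is the exterior algebra of a free $S$-module whose generators have odd degrees $g_1,\dots,g_r$.

When all the $g_i$ equal $1$, the ideal $(a)$ is called a \emph{quasi-complete intersection}. Such ideals are exactly those for which the cotangent complex $L_{S/R}$ has projective dimension at most two, see \cite{BMR, AHS}.

\sssec{}

Suppose that $R$ contains $\mathbb{Q}$, and allow the $g_i$ to be arbitrary. Adjoining polynomial variables to kill the classes $z_i$ turns the Koszul complex into a resolution of $S$. Hence $L_{S/R}$ is still perfect, with a generator in each degree $g_i+1$.

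Quillen conjectured in \cite[5.6]{Q} that, for an algebra of finite type over a noetherian ring, a cotangent complex of finite projective dimension has projective dimension at most two. This would force $g_i=1$ for all $i$. There is also an elementary restriction on the $g_i$, which comes from Serre's theorem on the partial Euler characteristics of a Koszul complex. We prove that, apart from the obvious bound $\sum g_i\le m$, this elementary restriction is the only one.

\ssec{The main results}

\sssec{}

Fix a field $k$ of characteristic zero. We write $D_n(S|R;-)=H_n(L_{S/R}\otimes_S-)$ for Andr\'e--Quillen homology.

\begin{mainthm}\label{thm:main}
Let $m\ge0$, and let $g_1\le\dots\le g_r$ be positive odd integers, with $r\ge1$. The following conditions are equivalent.
\begin{enumerate}
\item There are a noetherian local $k$-algebra $R$ and elements $a_1,\dots,a_m$ of its maximal ideal such that $H(a;R)$ is an exterior algebra over $S=R/(a)$ on free generators of degrees $g_1,\dots,g_r$.
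\item There is a surjection $R\to S$ of noetherian local $k$-algebras, with residue field $\kappa$, such that
$$
\sum_{n}\dim_\kappa D_n(S|R;\kappa)\,x^n=mx+x^{g_1+1}+\dots+x^{g_r+1}.
$$
\item We have
\begin{equation}\label{eqn:numerical}
g_1=1,\qquad g_{i+1}\le g_1+\dots+g_i\quad(1\le i<r),\qquad g_1+\dots+g_r\le m.
\end{equation}
\end{enumerate}
When they hold, one ring $R$ serves for both (1) and (2). It can be chosen essentially of finite type over $k$, with $S$ finite dimensional and with residue field $k$.
\end{mainthm}

\begin{example}
The degrees $(1,3)$ and $(1,1,3)$ never occur. The degrees $(1,1,1,3)$ occur with $m=6$. The Koszul homology modules are then free over $S$ of ranks $1,3,3,2,3,3,1$.
\end{example}

\begin{maincor}\label{cor:Quillen}
For every even $n\ge4$ there is a surjection $R\to S$ of local rings essentially of finite type over $k$ such that $D_j(S|R;-)\ne0$ exactly for $j\in\{1,2,n\}$. Its kernel has $2n-2$ generators. This number is the least possible among surjections of noetherian local $k$-algebras whose cotangent complex has projective dimension $n$ and for which $D_j(S|R;\kappa)=0$ for all odd $j\ge3$.
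\end{maincor}

Indeed, take $n-1$ degrees equal to $1$ and one degree equal to $n-1$. For the last assertion, \eqref{eqn:numerical} gives $m\ge2g_r$ whenever $g_r>1$.

\begin{rem}
Theorem \ref{thm:main} does not classify the perfect cotangent complexes that have terms in odd degrees greater than one. We also do not prove that $R$ can be chosen artinian or Cohen--Macaulay.
\end{rem}

\ssec{Relation to earlier work}

\sssec{}

Exterior Koszul homology first appeared in the work of Tate \cite{Tate} and Assmus \cite{Assmus} on complete intersections. Ideals whose Koszul homology is exterior on generators of degree one are studied in \cite{BMR, AHS}. Kustin and \c{S}ega \cite{KS} showed that each of them is a base change of a pair of nested complete intersection ideals.

\sssec{}

Quillen's conjecture was proved by Avramov \cite{Av} for maps of finite flat dimension. For such maps, Briggs and Iyengar \cite{BI} showed that the vanishing of a single Andr\'e--Quillen functor of positive degree suffices. The conjecture also holds for algebra retracts \cite{AI} and for surjections of finite complete intersection dimension \cite{Soto}. Sch\"urg \cite{Sch} has recently proved it in positive characteristic. Corollary \ref{cor:Quillen} shows that this last theorem does not extend to characteristic zero.

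\sssec{}

The examples closest in spirit to ours are the modules of finite projective dimension constructed by Dutta, Hochster and McLaughlin \cite{DHM}, by Heitmann \cite{Heit} and by Ma \cite{Ma}. We do not use them.

We do use several classical techniques: the choice of maps in general position on the punctured spectrum, as in \cite{Bruns}; the stability of exactness under small adic perturbations, as in \cite{Eis}; the factorization of a nilpotent extension into small extensions, as in \cite{Schl}; and homotopy transfer \cite{LV}.

\ssec{Conventions}

\sssec{}

Complexes are graded homologically, and the shift $[j]$ raises degrees by $j$. DG algebras are graded-commutative and live in non-negative degrees. The trivial square-zero extension of $A$ by a DG module $N$ is denoted by $A\ltimes N$. The truncation $\tau_{\le e}$ discards the terms of degree greater than $e$ and divides the term of degree $e$ by the boundaries.

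\sssec{}

We put $Q=k[a_1,\dots,a_m]_{(a_1,\dots,a_m)}$. Its maximal ideal is $\m$, its fraction field is $F$, and $U=\Spec Q\setminus\{\m\}$. For a complex $M$ of $Q$-modules and a prime $\p$, we write
$$
M(\p)=M\otimes_Q\kappa(\p),\qquad \Hb(M)=H(a;M)=\Tor^Q(k,M).
$$
If $H(M)$ is finitely generated, then $\pd M_\p$ is the top degree in which $\Tor^Q(\kappa(\p),M)$ is nonzero. We have $\pd M_\p\le\pd M_\m$.

\sssec{}

Our DG $Q$-algebras $A$ have $A_0$ finitely generated over $Q$ (or over a localization of $Q$) and each $A_j$ finite over $A_0$. Such an algebra receives a quasi-isomorphism from a \emph{semi-free} one, that is, from a DG algebra which is free as a graded-commutative algebra, with finitely many variables in each degree.

\ssec{Contents of the paper}

Section \ref{sec:outline} explains the construction informally. Section \ref{sec:Tate} proves that \eqref{eqn:numerical} is necessary and reduces Theorem \ref{thm:main} to an existence statement, Theorem \ref{thm:existence}. Section \ref{sec:admissible} builds a DG algebra with the required Koszul homology and a large supply of modules over it. Section \ref{sec:cancel} uses these modules to remove the higher homology of the algebra, except for a torsion-free module in degree one. Section \ref{sec:ring} removes that module and completes the proof.

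\section{Outline of the construction}\label{sec:outline}

This section is only a guide, and the proofs do not depend on it. Assume that $m=g_1+\dots+g_r$, and let $E=\Lambda_k(z_1,\dots,z_r)$.

\ssec{Modules}

\sssec{}

We look for a DG $Q$-algebra $A$ with $\Hb(A)\cong S\otimes_kE$ and $H_{>0}(A)=0$. The algebra $Q\otimes_kE$ with zero differential has the first property, and this property survives deformations whose parameters lie in $\m$. So we try to deform until the higher homology disappears.

\sssec{}

We first construct a finite $Q$-algebra $Y$ which acts on $Q\otimes_kE$ in the derived category. The action induces the free action of $E$ on Koszul homology, but it becomes trivial after inverting a suitable element $\lambda$. Away from $\lambda=0$, a large direct sum of copies of $Q\otimes_kE$ can then be deformed into any prescribed complex of Euler characteristic zero. The inequalities \eqref{eqn:numerical} say precisely that there is enough room for this in every degree.

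\sssec{}

Such a deformation has uncontrolled homology along $\lambda=0$. We therefore add up many of them, with the hypersurfaces $\lambda=0$ in general position. At each point of $U$, at most $m-1$ of the summands are uncontrolled, and the others are numerous enough to cancel their homology. This is the main step, Proposition \ref{prop:cancel}.

\ssec{Algebras}

\sssec{}

Square-zero extensions by the resulting complexes remove the higher homology of $A$ one class at a time. They cannot remove all of it. Indeed, $A$ has Euler characteristic zero, whereas its unit survives at the generic point of $\Spec Q$ in every nilpotent extension.

\sssec{}

To finish, we deform the generic fibre of $A$ to an algebra of the form $D\otimes\Lambda(\eta)$, and then make $d\eta$ a nonzero scalar. Once denominators are cleared, these deformations are $\m$-adically small, so they do not undo the earlier steps.

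\section{Tate resolutions and the numerical condition}\label{sec:Tate}

In this section we prove the easy implications of Theorem \ref{thm:main}. We then record two lemmas that will be used repeatedly.

\ssec{Necessity}

\sssec{}\label{sssec:Tate}

By a \emph{Tate resolution of type $(m;g_1,\dots,g_r)$} we mean a DG algebra
$$
K(a_1,\dots,a_m;R)[t_1,\dots,t_r],\qquad |t_i|=g_i+1,
$$
obtained from the Koszul complex by adjoining polynomial variables, whose homology is $S=R/(a)$.

Condition (1) of Theorem \ref{thm:main} provides such a resolution. Let $dt_i$ be a cycle representing $z_i$, and filter by the degree in the variables $t_i$. The first page of the spectral sequence is $\Lambda_S(z)[t]$ with $dt_i=z_i$, and its homology is $S$ because the characteristic is zero.

\sssec{}\label{sssec:cotangent}

In characteristic zero, if $R[X]\to S$ is a semi-free resolution, then $L_{S/R}\simeq\Omega_{R[X]/R}\otimes_{R[X]}S$, see \cite[\S9]{Q}. This is a complex of free $S$-modules with basis $X$. Every surjection of noetherian local rings has a minimal resolution of this kind, for which $X$ lies in positive degrees and the differential of $L_{S/R}\otimes_S\kappa$ is zero \cite[\S7.2]{IFR}. Thus condition (2) also provides a Tate resolution of type $(m;g_1,\dots,g_r)$.

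Conversely, suppose that we have such a Tate resolution, and that $a$ is a minimal generating set of $(a)$. Then condition (2) holds. Indeed, by parity the differential of $L_{S/R}\otimes_S\kappa$ can be nonzero only from degree two to degree one. There it is given by the coefficients of relations among the $a_\alpha$, and these are non-units.

\begin{prop}\label{prop:necessity}
If a noetherian local $k$-algebra has a Tate resolution of type $(m;g_1,\dots,g_r)$, then \eqref{eqn:numerical} holds.
\end{prop}

\begin{proof}
Localize at a minimal prime of $(a)$ and complete. Thus we may assume that $R$ is complete and $S$ is artinian. Put $K=K(a;R)$ and $K^i=K[t_1,\dots,t_i]$. The derivative $\partial/\partial t_i$ is a surjective chain map $K^i\to K^i[g_i+1]$ with kernel $K^{i-1}$. It gives a triangle
$$
K^i[g_i]\longrightarrow K^{i-1}\longrightarrow K^i.
$$
We apply descending induction, starting from $K^r\simeq S$. We find that $K$ is an iterated extension of the complexes $S[\sum_{i\in I}g_i]$, one for each $I\subseteq\{1,\dots,r\}$. We also find that the top homology of $K$ is $S$, in degree $e=g_1+\dots+g_r$. In particular $e\le m$.

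For a complex $C$ with homology of finite length, put
$$
\chi_j(C)=\sum_{i\ge j}(-1)^{i-j}\length H_i(C).
$$
We have $\chi_j(K)>0$ for $1\le j\le e$. This is Serre's theorem \cite[Chapter IV, Appendix II]{Serre}, and in our case the proof is short. The ring $R$ is finite over the power series ring in $m$ variables over a coefficient field, with the variables acting as the $a_\alpha$. The $i$th term of its minimal free resolution over this ring has rank $\length H_i(K)$. So this resolution has length $e$, and $\chi_j(K)$ is the rank of its $j$th differential, which is positive.

In particular $H_1(K)\ne0$, which forces $g_1=1$. Suppose that $g_{i+1}>e_i:=g_1+\dots+g_i$ for some $i\ge1$. The exterior algebra $E=\Lambda_k(z_1,\dots,z_r)$ has Euler characteristic zero. So does its part in degrees at most $e_i$, which is $\Lambda_k(z_1,\dots,z_i)$. Hence $\chi_{e_i+1}(E)=0$. By the long exact sequence, $\chi_j$ is subadditive on extensions. Therefore
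$$
\chi_{e_i+1}(K)\le\length(S)\,\chi_{e_i+1}(E)=0,
$$
a contradiction.
\end{proof}

\ssec{The existence statement}

The rest of the paper proves the following result.

\begin{thm}\label{thm:existence}
Assume \eqref{eqn:numerical}, and assume that $m=g_1+\dots+g_r\ge2$. There is a finite local $Q$-algebra $R$, admitting a $Q$-algebra map to $Q/\m^2$, such that
$$
\Hb(R)\cong(R/\m R)\otimes_k\Lambda_k(z_1,\dots,z_r),\qquad |z_i|=g_i,
$$
as graded algebras.
\end{thm}

\sssec{}

Let us deduce Theorem \ref{thm:main}. The map to $Q/\m^2$ shows that $a$ minimally generates $\m R$. So $R$ satisfies both (1) and (2), by Sections \ref{sssec:Tate} and \ref{sssec:cotangent}. When $m=r=1$, take $R=k[a_1]/(a_1^2)$. To increase $m$ by one, adjoin a polynomial variable to $R$, localize, and append the variable to $a$. This does not change the Koszul homology. Thus (3) implies (1) and (2), and Proposition \ref{prop:necessity} gives the converses.

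From now on, the hypotheses of Theorem \ref{thm:existence} are in force.

\ssec{Two lemmas}

The first is a form of the acyclicity lemma of Peskine and Szpiro.

\begin{lem}\label{lem:depth}
Let $M$ be a complex of $Q$-modules with finitely generated homology. If $H_{>s}(M)=0$ and $\p$ is an associated prime of $H_s(M)$, then $\pd M_\p=s+\hgt\p$. In particular, if $\pd M_\p\le\hgt\p$ for every $\p$, then $H_{>0}(M)=0$.
\end{lem}

\begin{proof}
Resolve $\kappa(\p)$ by the Koszul complex on a regular system of parameters of $Q_\p$. Its tensor product with $M$ has no homology above degree $s+\hgt\p$. In that degree, its homology is the socle of $H_s(M)_\p$.
\end{proof}

\sssec{}

A \emph{family} is a complex of $Q[u_1,\dots,u_n]$-modules whose underlying graded module has the form $N[u_1,\dots,u_n]$, for a graded $Q$-module $N$. We write $N_{u=c}$ for its specialization at $c=(c_1,\dots,c_n)$.

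\begin{lem}\label{lem:family}
If $c_1,\dots,c_n\in\m$, there is an isomorphism $\Hb(N_{u=c})\cong\Hb(N_{u=0})$. It is natural in the family, is compatible with $Q[u]$-bilinear products, and is the identity for constant families.
\end{lem}

\begin{proof}
The sequence $u-c$ is regular on $N[u]$, so $\Hb(N_{u=c})=H(a,u-c;N[u])$. Writing the $c_i$ as linear combinations of the $a_\alpha$ gives an isomorphism
$$
K(a,u-c;Q[u])\cong K(a,u;Q[u])
$$
of DG algebras over $K(a;Q[u])$. Tensor it with the family.
\end{proof}

\section{Admissible complexes and admissible algebras}\label{sec:admissible}

The constructions in this section treat one generator $z_i$ at a time. We therefore fix $0\le p\le r$ and put
$$
E=\Lambda_k(z_1,\dots,z_p),\qquad e=g_1+\dots+g_p\le m.
$$
We also fix an exponent $\nu\ge1$. A \emph{form} is a nonzero $k$-linear combination $\lambda$ of $a_1^\nu,\dots,a_m^\nu$. The open sets $\Spec Q_\lambda$ cover $U$.

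\ssec{The ring $Y$}

\sssec{}

Let $W_g^\nu$ be the following truncated Koszul complex. It is free over $Q$ on the exterior monomials $b_\sigma$, where $\sigma\subseteq\{1,\dots,m\}$ and $|\sigma|\le g$. The element $b_\sigma$ has degree $g-|\sigma|$. In positive degrees, the differential is left exterior multiplication by $\sum_\alpha a_\alpha^\nu b_\alpha$.

Taking the coefficient of $b_\emptyset$ gives a chain map $W_g^\nu\to Q[g]$. For $\nu'\ge\nu$ there is a chain map
\begin{equation}\label{eqn:transition}
W_g^\nu\longrightarrow W_g^{\nu'},\qquad b_\sigma\longmapsto\prod_{\alpha\in\sigma}a_\alpha^{\nu'-\nu}\,b_\sigma,
\end{equation}
which commutes with the maps to $Q[g]$.

After inverting a form, $\sum a_\alpha^\nu b_\alpha$ is part of a basis of the span of the $b_\alpha$. So $W_g^\nu$ becomes the direct sum of a contractible complex and a free module in degree zero.

\sssec{}\label{sssec:Y}

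Define
$$
\wt Y=\bigotimes_{i=1}^p\bigl(Q\ltimes W_{g_i}^\nu\bigr),\qquad Y=H_0(\wt Y),
$$
with tensor products over $Q$. The complex $\wt Y$ is finite free of length $e\le m$, and it has projective dimension zero at the points of $U$. By Lemma \ref{lem:depth}, $\wt Y\to Y$ is a quasi-isomorphism. The maps $W_{g_i}^\nu\to Q[g_i]$ define a map of DG algebras $\wt Y\to Q\otimes_kE$, and hence an algebra map
$$
\Hb(Y)\longrightarrow E.
$$

We have $Y=Q\oplus\n$ with $\n$ a nilpotent ideal. For every form $\lambda$, the quotients $\n^i/\n^{i+1}$ become free over $Q_\lambda$. We regard every $Q$-module as a $Y$-module on which $\n$ acts by zero.

\begin{defin}
An \emph{admissible complex of size $w$} is a complex $N$ of finitely generated $Y$-modules, concentrated in degrees $[0,e]$, such that:
\begin{itemize}
\item the terms of $N$ are locally free over $Q$ on $U$;
\item $\Hb(N)\cong E^{w}$ as graded $\Hb(Y)$-modules.
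\end{itemize}
\end{defin}

Such a complex is quasi-isomorphic over $Q$ to a free complex of total rank $w\dim E$. Consequently
\begin{equation}\label{eqn:bound}
\dim H(N(\q))\le w\dim E\qquad\text{for all }\q\in U.
\end{equation}

\ssec{Prescribing a complex away from a hypersurface}

\sssec{}

We say that $N$ \emph{realizes $C$ away from $\lambda$} if there are $Y$-linear chain maps
$$
C\xrightarrow{\ \iota\ }N\xrightarrow{\ \pi\ }C
$$
such that $\pi\iota$ is multiplication by a power of $\lambda$, and $\iota$ becomes a quasi-isomorphism after inverting $\lambda$.

\begin{lem}\label{lem:split}
Let $G=Q\otimes_kE$, with zero differential and with $\n$ acting by zero. For every form $\lambda$, there is an admissible complex of size $1$ that realizes $G$ away from $\lambda$.
\end{lem}

\begin{proof}
Regard $Q\otimes_kE$ as a DG $\wt Y$-module through the map of Section \ref{sssec:Y}. Choose a semi-free resolution $\wt L$ of it, in non-negative degrees and finitely generated in each degree. Put $L=Y\otimes_{\wt Y}\wt L$. We obtain $\wt Y$-linear quasi-isomorphisms
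\begin{equation}\label{eqn:zigzag}
Q\otimes_kE\longleftarrow\wt L\longrightarrow L.
\end{equation}
Thus $L$ is a complex of finite free $Y$-modules, and $\Hb(L)\cong E$ over $\Hb(Y)$.

Over $Q_\lambda$, each map $W_{g_i}^\nu\to H_0(W_{g_i}^\nu)$ splits. Hence $\wt Y_\lambda\to Y_\lambda$ has a section that is a map of DG algebras. Its composite with $\wt Y_\lambda\to Q_\lambda\otimes_kE$ kills $\n$. Restricting \eqref{eqn:zigzag} along this section shows that $L_\lambda\cong G_\lambda$ in the derived category of $Y_\lambda$.

Morphisms in the derived category between complexes with finitely generated homology commute with localization. So there are morphisms $G\to L\to G$ in the derived category of $Y$ which become invertible over $Q_\lambda$ and whose composite is a power $\lambda^c$. Let $\epsilon:P\to G$ be a resolution by finite free $Y$-modules in non-negative degrees. Represent the two morphisms by chain maps $f:P\to L$ and $f':L\to G$, and choose a null-homotopy of $\lambda^c\epsilon-f'f$. Put
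$$
N'=\cone\bigl((\epsilon,-f):P\to G\oplus L\bigr).
$$
The inclusion of $L$ in $N'$ is a quasi-isomorphism. Let $\iota$ be the inclusion of $G$. The map $(\lambda^c,f')$ and the null-homotopy define a chain map $\pi:N'\to G$ with $\pi\iota=\lambda^c$.

Finally, take $N=\tau_{\le e}N'$. It is quasi-isomorphic to $N'$, and $\pi$ factors through it. For $\q\in U$, the terms of $N'_\q$ are free over $Q_\q$, and $H_{>e}(N'(\q))=0$. Therefore the new term $N_e$ is also free at $\q$.
\end{proof}

\begin{prop}\label{prop:realize}
Assume that $p\ge1$, and let $\lambda$ be a form. Let $C$ be a complex of finitely generated $Y$-modules in degrees $[0,e]$, with $\sum(-1)^j\rank_QC_j=0$. Suppose that $C_\lambda$ has a finite filtration by $Y_\lambda$-subcomplexes whose quotients have the form $Q_\lambda[j]$.

Then some admissible complex realizes $C$ away from $\lambda$. Its size can be chosen to depend only on the ranks of the $C_j$.
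\end{prop}

\begin{proof}
The Poincar\'e polynomial of $E$ is $(1+x)\gamma(x)$, where $\gamma(x)=\prod_{i=2}^p(1+x^{g_i})$. By \eqref{eqn:numerical} and induction on $p$, the coefficients of $1,x,\dots,x^{e-1}$ in $\gamma$ are all positive. We also have $\sum\rank(C_j)x^j=(1+x)\gamma'(x)$, for an integer polynomial $\gamma'$ of degree less than $e$.

Choose $w$ so that $w\gamma-\gamma'$ has non-negative coefficients. By adding contractible complexes $Q\xrightarrow{1}Q$ to $C$, we obtain a complex $C'$ with the same ranks as $G^w$.

Choose a homogeneous basis of $C'_\lambda$ in which the differential and the elements of $\n$ act by strictly lower triangular matrices. After rescaling the basis vectors by powers of $\lambda$, all the entries lie in $Q$. Multiply each entry in position $(j,i)$ by $u^{j-i}$. This defines a family of complexes of $Y$-modules on the graded module $G^w[u]$. Its differential has the form $u\delta$, and $y\in\n$ acts as $u\mu(y)$, where
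\begin{equation}\label{eqn:identities}
\delta^2=0,\qquad\delta\mu(y)=\mu(y)\delta,\qquad u\,\mu(y)\mu(y')=\mu(yy').
\end{equation}
If $u$ is specialized to a power of $\lambda$, the result is isomorphic to $C'$ over $Q_\lambda$.

Lemma \ref{lem:split} gives an admissible complex $N$ of size $w$ and maps $G^w\xrightarrow{\iota}N\xrightarrow{\pi}G^w$ with $\pi\iota=\lambda^c$. Substitute $u=\lambda^cv$, and define a new differential and a new action of $y\in\n$ on $N[v]$ by
$$
d+v\,\iota\delta\pi,\qquad y+v\,\iota\mu(y)\pi.
$$
The maps $d\iota$, $\pi d$, $y\iota$ and $\pi y$ all vanish. Together with \eqref{eqn:identities}, this shows that we have a family of complexes of $Y$-modules.

Specialize at $v=\lambda$. By Lemma \ref{lem:family}, the result is admissible of size $w$. After inverting $\lambda$, it is the direct sum of the image of $\iota$ and the kernel of $\pi$. The first summand is isomorphic to $C'_\lambda$. The second has not been changed and is acyclic. So $C_\lambda$ is a direct summand with acyclic complement, and clearing denominators gives the required maps.
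\end{proof}

\ssec{Admissible algebras}

\begin{defin}
An \emph{admissible algebra} is a DG $Q$-algebra $A$ with a map $A\to Y$, such that:
\begin{itemize}
\item $H(A)$ is a finitely generated $Q$-module, and the augmentation $H_0(A)\to Y/\n=Q$ has nilpotent kernel;
\item there are classes in $\Hb(A)$ which map to $z_1,\dots,z_p\in E$ and induce an isomorphism $\Hb_0(A)\otimes_kE\cong\Hb(A)$.
\end{itemize}
\end{defin}

Admissible complexes are DG $A$-modules through the map $A\to Y$. A semi-free model of an admissible algebra is again admissible.

\begin{lem}\label{lem:extension}
Let $A$ be an admissible algebra and $N$ an admissible complex. Let $\theta:A\to N$ be a $Q$-linear derivation of degree $-1$ with $d\theta+\theta d=0$, and let $c\in\m$. Then $A\ltimes N$, with differential $d+c\theta$, is admissible.
\end{lem}

\begin{proof}
The first condition is clear. Apply Lemma \ref{lem:family} to the family with differential $d+u\theta$. It identifies the Koszul homology algebra, compatibly with the maps to $E$, with $\Hb(A)\ltimes E^w$.
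\end{proof}

\begin{prop}\label{prop:seed}
For every $0\le p\le r$, there is an exponent $\nu$ for which an admissible algebra exists.
\end{prop}

\begin{proof}
For $p=0$, take $\nu=1$ and $A=Y=Q$. Suppose that $A$ is admissible for $p$ and $\nu$, and put $g=g_{p+1}$. We will adjoin an exterior variable $z$ of degree $g$.

\smallskip

\emph{Step 1: auxiliary complexes.} For a large integer $l\ge\nu$, put $c_\alpha=a_\alpha^l$ and $c_\sigma=\prod_{\alpha\in\sigma}c_\alpha$. We claim that for each $\sigma$ with $1\le|\sigma|\le g$ there are an admissible complex $N_\sigma$ and chain maps
$$
Y[g-|\sigma|]\xrightarrow{\ \iota_\sigma\ }N_\sigma\xrightarrow{\ \pi_\sigma\ }Y[g-|\sigma|],\qquad\pi_\sigma\iota_\sigma=c_\sigma.
$$
If $p=0$, then $g=1$ and we take $N_\sigma=Q$. If $p\ge1$, then $g\le e$. In this case apply Proposition \ref{prop:realize} to $Y[j]\oplus Y[j+1]$, where $j=g-|\sigma|$, and to $\lambda=a_\alpha^\nu$ for some $\alpha\in\sigma$. Keep the first summand, and multiply $\iota$ by a monomial so that the composite is $c_\sigma$. One value of $l$ works for all $\sigma$.

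\smallskip

\emph{Step 2: the algebra.} Regard $\pi_\sigma$ as a map to $Y$ that vanishes on boundaries, and $\iota_\sigma$ as a map from $Y$ to the cycles. For $\alpha\notin\sigma$, define a sign by $b_\alpha\wedge b_\sigma=s(\alpha,\sigma)\,b_{\sigma\cup\alpha}$. Put $N=\bigoplus N_\sigma$, and define an operator on $N[u_1,\dots,u_m]$ by
$$
D=d+\sum_{1\le|\sigma|<g}\ \sum_{\alpha\notin\sigma}s(\alpha,\sigma)\,u_\alpha c_\alpha^{|\sigma|}\,\iota_{\sigma\cup\alpha}\pi_\sigma.
$$
In $D^2$, the map $\iota_{\sigma\cup\{\alpha,\beta\}}\pi_\sigma$ occurs twice, with opposite signs and with the same coefficient $u_\alpha u_\beta c_\sigma(c_\alpha c_\beta)^{|\sigma|+1}$. Hence $D^2=0$. The same computation with $\sigma=\emptyset$ shows that $\sum_\alpha u_\alpha\iota_{\{\alpha\}}(1)$ is a cycle. We obtain a family of DG algebras
$$
(A\ltimes N)\otimes_k\Lambda_k(z),\qquad Dz=\sum_\alpha u_\alpha\iota_{\{\alpha\}}(1).
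$$
Killing $N$ maps it to the constant family $Y\otimes_k\Lambda_k(z)$. Let $A'$ be the specialization at $u_\alpha=c_\alpha$. By Lemma \ref{lem:family},
\begin{equation}\label{eqn:newfibre}
\Hb(A')\cong\Bigl(\Hb(A)\ltimes\bigoplus_\sigma\Hb(N_\sigma)\Bigr)\otimes_k\Lambda_k(z),
\end{equation}
compatibly with the maps to $E'=E\otimes_k\Lambda_k(z)$.

\smallskip

\emph{Step 3: the structure map.} Put $\nu'=l(g+1)$. Define a map of graded algebras
$$
\psi:A'\longrightarrow Y\otimes_Q(Q\ltimes W_g^{\nu'})
$$
by using the given map on $A$, and setting
$$
\psi(z)=b_\emptyset,\qquad\psi(x)=c_\sigma^{\,g-|\sigma|}\,\pi_\sigma(x)\,b_\sigma\quad\text{for }x\in N_\sigma.
$$
For $x\in N_\sigma$ with $|\sigma|<g$, both $\psi(Dx)$ and $d\psi(x)$ equal
$$
\sum_{\alpha\notin\sigma}s(\alpha,\sigma)\,c_\alpha^{g+1}c_\sigma^{\,g-|\sigma|}\,\pi_\sigma(x)\,b_{\sigma\cup\alpha}.
$$
For $|\sigma|=g$, both vanish. Also $\psi(Dz)=\sum c_\alpha^{g+1}b_\alpha=db_\emptyset$. So $\psi$ is a map of DG algebras.

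Let $Y'$ be the ring attached to $p+1$ and $\nu'$. Passing to $H_0$ and applying \eqref{eqn:transition} to the first $p$ factors, we obtain a map $A'\to Y'$. The maps \eqref{eqn:transition} preserve the coefficient of $b_\emptyset$. Hence the composite $\Hb(A')\to\Hb(Y')\to E'$ is the map considered in \eqref{eqn:newfibre}. This proves the second condition for admissibility. The first holds because $A'$ is an iterated extension of $A$, $Az$, $N$ and $Nz$, and $H_0(A')$ is a quotient of $H_0(A)\ltimes N_0$.
\end{proof}

\section{Cancelling homology}\label{sec:cancel}

From now on $p=r$, so that $e=m$. We fix an exponent $\nu$ as in Proposition \ref{prop:seed}. We first improve Proposition \ref{prop:realize} by removing the unwanted higher homology along $\lambda=0$. We then apply the result to algebras.

\ssec{Cancellation for complexes}

\begin{prop}\label{prop:cancel}
Let $C$ be a complex of finite free $Q$-modules in degrees $[0,m-1]$, with Euler characteristic zero, and let $\p\in U$. There are an admissible complex $N$ and $Y$-linear chain maps $C\xrightarrow{\iota}N\xrightarrow{\pi}C$ such that:
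\begin{itemize}
\item $\pi\iota$ is multiplication by an element of $Q\setminus\p$;
\item the cone of $\iota$ has homology only in degree zero, and this homology is a torsion $Q$-module.
\end{itemize}
In particular, $H_j(N)\cong H_j(C)$ for all $j\ge1$.
\end{prop}

The proof occupies the rest of this subsection.

\sssec{The summands}

Choose a form $\lambda_0\notin\p$. By Proposition \ref{prop:realize}, there is an admissible complex $N^0$ realizing $C$ away from $\lambda_0$. Call the two maps $\iota_0$ and $\pi_0$.

Put $J=\Hom_Q(Y,Q)$ and $\ell=\rank_QY$. Define
$$
q_j=(2\ell)^{m-j}\quad(1\le j\le m),\qquad q_0=q_{m+1}=0,\qquad v_j=q_j+q_{j+1}.
$$
Let $B=\bigoplus_{j=0}^mJ^{v_j}[j]$, with zero differential. We have $\sum_{j\ge s}(-1)^{j-s}v_j=q_s$, so $B$ has Euler characteristic zero. Dualizing the $\n$-adic filtration of $Y$ shows that Proposition \ref{prop:realize} applies to $B$, for every form.

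For $i=1,\dots,h$, put $\lambda_i=\sum_\alpha i^\alpha a_\alpha^\nu$. Choose an admissible complex $N^i$ realizing $B$ away from $\lambda_i$, with maps $\iota_i$ and $\pi_i$. We take the $N^i$ to have a common size, independent of $h$. The integer $h$ will be chosen below. Set
$$
M=\cone(\iota_0)\oplus N^1\oplus\dots\oplus N^h.
$$
This complex lies in degrees $[0,m]$, and its terms are locally free on $U$.

\sssec{The choice of $h$}

Given $\q\in U$, call an index $i\ge1$ \emph{bad at $\q$} if $\lambda_i\in\q$, and \emph{good} otherwise. By the Vandermonde determinant, any $m$ of the $\lambda_i$ generate an $\m$-primary ideal. So at most $m-1$ indices are bad at $\q$. For good $i$, we have $H(N^i(\q))\cong B(\q)$.

Together with \eqref{eqn:bound}, this gives a constant $\beta$, independent of $h$, $s$ and $\q$, such that
\begin{equation}\label{eqn:partial}
\sum_{j\ge s}(-1)^{j-s}\dim H_j(M(\q))\le h\ell q_s+\beta.
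\end{equation}
For $2\le s\le m$ we have $v_{s-1}\ge2\ell q_s$. We can therefore choose $h\ge m$ so large that
\begin{equation}\label{eqn:h}
(h-m+1)v_{s-1}\ \ge\ h\ell q_s+\beta+(m-1)\ell v_{s-1}+m\qquad(2\le s\le m).
\end{equation}

\sssec{The modifications}\label{sssec:moves}

We change the differential $d_s:M_s\to M_{s-1}$ for $s=m,m-1,\dots,1$, in that order. At step $s$, let $Z=\coker d_{s+1}$, and replace $d_s$ by
\begin{equation}\label{eqn:move}
d_s+\sum_{i=1}^h\iota_i\phi_i,\qquad\phi_i\in\m\Hom_Y(Z,B_{s-1}).
\end{equation}
The result is a complex. Indeed, the $\phi_i$ vanish on boundaries, and $d_{s-1}$ has not yet been changed, so it still kills the images of the $\iota_i$.

The sum $N=N^0\oplus N^1\oplus\dots\oplus N^h$ remains a subcomplex, with quotient $C[1]$. It remains admissible by Lemma \ref{lem:family}: write the $\phi_i$ as linear combinations with coefficients in $\m$, and replace the coefficients by variables. Thus $M$ remains the cone of a chain map $\iota:C\to N$.

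The new terms have no component in $N^0$. Hence the projection $N\to N^0$ is still a chain map, and its composite with $\iota$ is still $\iota_0$. Let $\pi$ be this projection followed by $\pi_0$. Then $\pi\iota$ is a power of $\lambda_0$. It remains to choose the $\phi_i$ so that $M$ has the required homology.

\sssec{The steps $s\ge2$}

Assume inductively that $H_{>s}(M(\q))=0$ for all $\q\in U$. We will arrange that $H_s(M(\q))=0$ as well.

The assumption implies that $Z$ is locally free on $U$. The kernel of $d_s:Z(\q)\to M_{s-1}(\q)$ is $H_s(M(\q))$. The left side of \eqref{eqn:partial} depends only on the ranks of the terms and on the rank of $d_s$ at $\q$, and these have not changed so far. Therefore this kernel has dimension at most $h\ell q_s+\beta$.

Evaluation at $1\in Y$ identifies $\Hom_Y(Z,J)$ with $\Hom_Q(Z,Q)$. So each $\phi_i$ amounts to $v_{s-1}$ linear functionals on $Z$. We choose them from a finite dimensional $k$-space that generates $\m\Hom_Q(Z,Q)$. This space spans the dual of $Z(\q)$ for every $\q\in U$. The possible choices are the $k$-points of an affine space $\mathbb{A}^n$. Let $\Sigma\subseteq U\times\mathbb{A}^n$ be the closed set over which \eqref{eqn:move} fails to be injective on the fibre of $Z$.

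Fix $\q$, and suppose that a vector of $Z(\q)$ is killed by \eqref{eqn:move}. For a good index $i$, project to $N^i$ and apply $\pi_i$. This kills the image of $d_s$, because $B$ has zero differential. Since $\pi_i\iota_i$ is invertible at $\q$, the vector is killed by $\phi_i$. Hence it is also killed by
$$
d_s+\sum_{i\text{ bad}}\iota_i\phi_i.
$$
Whatever the bad $\phi_i$ are, the kernel of this last map has dimension
$$
b\le h\ell q_s+\beta+(m-1)\ell v_{s-1}.
$$
By \eqref{eqn:h}, the good $\phi_i$ supply $b'\ge b+m$ arbitrary functionals on this kernel. If $b\geq 1$, the $b'\times b$ matrices of rank less than $b$ have codimension $b'-b+1\ge m+1$; if $b=0$, there are none. The same reasoning applies over any extension of $\kappa(\q)$. So every fibre of $\Sigma\to U$ has codimension at least $m+1$.

Thus the points of $\Sigma$ have codimension at least $m+1$ in $\mathbb{A}^m\times\mathbb{A}^n$. Since $\Sigma$ has finitely many irreducible components, its closure there has dimension less than $n$. So it does not dominate $\mathbb{A}^n$. Any $k$-point outside its image gives the required $\phi_i$.

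\sssec{The step $s=1$}

Now $H_{\ge2}(M(\q))=0$ for all $\q\in U$. Over the fraction field, consider
$$
B'=\bigoplus_{i=1}^h\iota_i(B)\otimes_QF\ \subseteq\ M\otimes_QF.
$$
This is a subcomplex. The quotient has not been affected by the modifications, so it is acyclic. Hence $B'$ is exact in degrees at least two. Its differential from degree one to degree zero is still zero.

The module $J_F=J\otimes_QF$ is the indecomposable injective module over the artinian local ring $Y\otimes_QF$, and $B'_j\cong J_F^{hv_j}$. Splitting $B'$ from the top, we find
$$
H_1(M\otimes_QF)=H_1(B')\cong J_F^{hq_1}\cong B'_0.
$$
The left side is a submodule of $Z\otimes_QF$. Since $B'_0$ is injective, the isomorphism extends to a map $Z\otimes_QF\to B'_0$. After multiplication by a suitable nonzero element of $Q$, this map has the form $\sum\iota_i\phi_i$ allowed in \eqref{eqn:move}. This last modification makes $B'$ acyclic, and hence also $M\otimes_QF$.

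We now have $\pd M_\q\le1$ for all $\q\in U$, and $M$ is acyclic at the generic point. Moreover $\pd M_\m\le m$, because $N$ is admissible and $C$ lies in degrees at most $m-1$. By Lemma \ref{lem:depth}, $H_{>0}(M)=0$. This proves Proposition \ref{prop:cancel}. \qed

\ssec{Cancellation for algebras}

A single square-zero extension need not kill a given homology class, since the class may be a product. The following lemma shows that finitely many extensions suffice.

\begin{lem}\label{lem:tower}
Let $A$ be a semi-free admissible algebra and $\p$ a prime of $Q$. Let $x\in H_s(A_\p)$ be nonzero, with $s\ge1$. There are surjections of DG $Q_\p$-algebras
$$
T^n\longrightarrow\dots\longrightarrow T^1\longrightarrow T^0=A_\p
$$
such that $x$ is not in the image of $H_s(T^n)$. The kernel of each map is $\kappa(\p)[j]$ for some $0\le j<s$, and the algebra acts on this kernel through its augmentation to $\kappa(\p)$.
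\end{lem}

\begin{proof}
For every variable $y$ of $A$ of positive degree, introduce a new variable $y'$ of degree $|y|-1$. Let $\wt T$ be the free graded-commutative $Q_\p$-algebra on all the old and new variables, with $dy=y'$ and $dy'=0$. Since the characteristic is zero, $H_{>0}(\wt T)=0$. Sending $y'$ to $dy$ defines a surjection $\wt T\to A_\p$. Let $\fa$ be its kernel.

The connecting map embeds $H_s(A_\p)$ in the finite $\wt T_0$-module $\fa_{s-1}/d\fa_s$. Let $\fM$ be the kernel of the augmentation $\wt T_0\to\kappa(\p)$. Since $H_0(A_\p)$ is local, the annihilator of $x$ is contained in $\fM$. By Krull's intersection theorem, the image of $x$ does not lie in $\fM^c(\fa_{s-1}/d\fa_s)$ for some $c$.

Consider the DG ideal $\fb=\fa_{\ge s}+d\fa_s+\fM^c\fa$. The kernel of $\wt T/\fb\to A_\p$ is $\fa/\fb$. It has finite length and lies in degrees $[0,s-1]$. The class $x$ has nonzero image in $H_{s-1}(\fa/\fb)$, so it does not lift to $H_s(\wt T/\fb)$.

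The kernel of the augmentation of $\wt T$ is a DG ideal that acts nilpotently on $\fa/\fb$. Hence the DG module $\fa/\fb$ has a composition series whose factors have the form $\kappa(\p)[j]$. The corresponding quotients of $\wt T/\fb$ are the required algebras.
\end{proof}

\begin{prop}\label{prop:twoterm}
There is an admissible algebra $A$ such that $H_{\ge2}(A)=0$ and $H_1(A)$ is a torsion-free $Q$-module.
\end{prop}

\begin{proof}
Start with any semi-free admissible algebra $A$, and suppose that $H_{>s}(A)=0$, where $s\ge1$. Let $H'$ be $H_s(A)$ if $s\ge2$, and the torsion submodule of $H_1(A)$ if $s=1$. Assume that $H'\ne0$. Choose a minimal prime $\p$ of its support and a nonzero element $x\in H'_\p$.

We will construct a map of admissible algebras $A'\to A$ that is injective on homology in degrees at least $s$, and such that $x$ is not in the image of $H_s(A'_\p)$. This suffices. The operation does not enlarge the support of $H'$, and it decreases the length of $H'_\p$. By noetherian induction, finitely many repetitions make $H'$ vanish. We then pass from $s$ to $s-1$, and we stop after the case $s=1$.

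\smallskip

\emph{Step 1: replacements for the residue field.} Since $A$ is admissible, $\pd A_\m=m$. Lemma \ref{lem:depth} gives $s+\hgt\p\le m$, and in particular $\p\in U$. For each $0\le j<s$, we choose a complex $C$ as follows.
\begin{itemize}
\item If $\p\ne0$, prime avoidance gives a regular sequence $f$ in $Q$ that generates $\p Q_\p$. Take $C=K(f;Q)[j]$.
\item If $\p=0$, then $s\ge2$. Take $C=Q[j]\oplus Q[j']$, where $j'=j\pm1$ lies in $[0,s-1]$.
\end{itemize}
In both cases $C$ lies in degrees $[0,m-1]$, has Euler characteristic zero, and satisfies $H_{\ge s}(C)=0$. There is a chain map $\rho:C_\p\to\kappa(\p)[j]$, which is a surjective quasi-isomorphism in the first case and a split surjection in the second.

Apply Proposition \ref{prop:cancel} to $C$ and $\p$, obtaining $N$, $\iota$ and $\pi$. Then $H_{\ge s}(N)=0$.

\smallskip

\emph{Step 2: lifting the tower.} Take the tower of Lemma \ref{lem:tower}. We construct semi-free admissible algebras $A^n\to\dots\to A^0=A$, together with compatible maps $A^i\to T^i$. Suppose that $A^i\to T^i$ has been constructed. Let $\kappa(\p)[j]$ be the kernel of $T^{i+1}\to T^i$, and use the data of Step 1 for this $j$.

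Lift $A^i\to T^i$ to a map of graded algebras $\varphi:A^i\to T^{i+1}$. Then
$$
\delta=d\varphi-\varphi d:A^i\longrightarrow\kappa(\p)[j]
$$
is a derivation of degree $-1$ that anticommutes with $d$.

Let $\mathfrak{j}$ be the kernel of the augmentation $A^i\to Q$. Derivations of this kind into a complex killed by $\mathfrak{j}$ are the same as chain maps of degree $-1$ out of $\mathfrak{j}/\mathfrak{j}^2$. The latter is a non-negatively graded complex of finite free $Q$-modules. So $\delta$ lifts along $\rho$. Since $C$ is bounded, we may clear denominators. We obtain a derivation $\theta:A^i\to C$, anticommuting with $d$, such that $\rho\theta$ is $\delta$ times an element of $Q\setminus\p$.

Choose $c\in\m\setminus\p$, and give $A^i\ltimes N$ the differential $d+c\,\iota\theta$. This algebra is admissible by Lemma \ref{lem:extension}. Dividing $\rho\pi$ by a unit of $Q_\p$, we obtain a $Y$-linear chain map $\pi':N\to\kappa(\p)[j]$ with $\pi'\circ c\,\iota\theta=\delta$. It follows that
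$$
A^i\ltimes N\longrightarrow T^{i+1},\qquad(y,y')\longmapsto\varphi(y)+\pi'(y')
$$
is a map of DG algebras. Let $A^{i+1}$ be a semi-free model of its source.

Put $A'=A^n$. The map $A'\to A_\p$ factors through $T^n$, so $x$ does not lift. The homotopy fibre of $A'\to A$ is an iterated extension of complexes $N$ with $H_{\ge s}(N)=0$. This gives the required injectivity.
\end{proof}

\section{The construction of the ring}\label{sec:ring}

It remains to make the generic fibre acyclic. To control denominators, we use models of finite rank over $Q$. Their multiplication is associative only up to coherent homotopy.

\ssec{Finite models and their deformations}

\sssec{}

We use non-unital $C_\infty$-algebras. Such an algebra has operations $m_i$ of arity $i$ and degree $i-2$. The operation $m_1$ is a differential, and $m_2$ is a chain map that induces a commutative associative product on homology. We need the following facts, valid over a field of characteristic zero, see \cite[\S\S10.3--10.4]{LV}.

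\begin{itemize}
\item[(a)] Suppose that a complex $P$ is a deformation retract of a DG algebra. Then $P$ carries a $C_\infty$-structure quasi-isomorphic to that algebra. Its operations are given by universal formulas in the product, the inclusion, the retraction and the homotopy. In particular, $m_2$ is the product transported to $P$.
\item[(b)] Every $C_\infty$-algebra is $\infty$-isomorphic to the direct sum of one with $m_1=0$ and a contractible complex on which all higher operations vanish. Up to $\infty$-isomorphism, the first summand depends only on the quasi-isomorphism class.
\end{itemize}
A $C_\infty$-structure is a square-zero coderivation of a cofree Lie coalgebra, and an $\infty$-isomorphism is an isomorphism of such coalgebras that commutes with the coderivations.

\begin{defin}
A \emph{model} is a $Q$-multilinear $C_\infty$-structure on a finite free graded $Q$-module $P$, concentrated in degrees $[0,m]$, such that
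\begin{equation}\label{eqn:model}
\pd P_\p\le\max(1,\hgt\p)\qquad\text{for every prime }\p.
\end{equation}
\end{defin}

\sssec{}\label{sssec:transfer}

Let $A$ be as in Proposition \ref{prop:twoterm}, and take it semi-free. As a complex of free $Q$-modules, it is the direct sum of a contractible complex and a minimal one $P$. Since $P/\m P\cong\Hb(A)$, the complex $P$ is finite free and lies in degrees $[0,m]$. Apply (a) over $k$, using a $Q$-linear deformation retraction. The formulas produce $Q$-multilinear operations.

The result is a model. Indeed, for $\p\ne0$, the torsion-free module $H_1(A)_\p$ has projective dimension less than $\hgt\p$. This gives \eqref{eqn:model}.

\begin{lem}\label{lem:deform}
Let $P$ be a model. Let $T$ be a DG $F[u]$-algebra that is finite free and concentrated in degrees $0$ and $1$. Suppose that $P\otimes_QF$ is quasi-isomorphic to $T_{u=0}$.

Then there are a nonzero $c\in Q$ and a model $P'$ such that $P'\otimes_QF$ is quasi-isomorphic to $T_{u=c}$. Modulo $\m^2$, the model $P'$ is the direct sum of $P$ and a contractible complex with vanishing higher operations.
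\end{lem}

\begin{proof}
Add contractible free complexes in degrees $[0,m]$, with vanishing higher operations, to $P$ and to $T$. By (b), we can do this so that $P\otimes_QF$ becomes $\infty$-isomorphic to $T_{u=0}$. Conjugate the coderivation of $T$ by this fixed $\infty$-isomorphism. We obtain a $C_\infty$-structure on $P\otimes_QF[u]$ that specializes to the given one at $u=0$.

For degree reasons, $m_i=0$ for $i>m+2$. So the structure is given by finitely many polynomials in $F[u]$, whose constant terms lie in $Q$. Let $c$ be a common denominator of their coefficients, multiplied by a nonzero element of $\m^n$, where $n\ge2$. Specializing at $u=c$ gives a $C_\infty$-structure $P'$ over $Q$ that is congruent to $P$ modulo $\m^n$.

We claim that \eqref{eqn:model} holds for $P'$ when $n$ is large. Put $\rho_j=\sum_{i\ge j}(-1)^{i-j}\rank P_i$. The complex $P(\p)$ is exact in all degrees at least $j$ if and only if $d_i$ has rank at least $\rho_i$ at $\p$ for all $i\ge j$. Hence \eqref{eqn:model} says that, for $2\le j\le m$, the ideal of $\rho_j$-minors of $d_j$ has height at least $j$. Here the unit ideal has infinite height.

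This condition on the height holds if and only if the minors, together with $m-j$ suitable elements of $\m$, generate an ideal containing a power of $\m$. By Nakayama's lemma, that property is preserved when the minors are changed by elements of a higher power of $\m$.
\end{proof}

\sssec{}

The families to which we apply this lemma come from a standard degeneration. Call a finite dimensional DG $F$-algebra \emph{local} if it has an augmentation to $F$ with nilpotent kernel. If $T$ is such an algebra and $V$ is a graded vector space, we form $T\ltimes V$ using the zero differential on $V$ and the action through the augmentation.

\begin{lem}\label{lem:Rees}
Let $T'\to T$ be a surjection of finite dimensional local DG $F$-algebras. Let $V$ be the graded vector space underlying its kernel. There is a finite free DG $F[u]$-algebra whose fibre at $u=0$ is $T\ltimes V$, and whose fibres at nonzero values of $u$ are isomorphic to $T'$.
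\end{lem}

\begin{proof}
Choose a homogeneous basis $y_1,\dots,y_n$ of the kernel such that the differential and the augmentation ideal send $y_i$ into the span of the $y_j$ with $j>i$. Complete it to a homogeneous basis of $T'$ consisting of $1$ and elements of the augmentation ideal. Give $y_i$ weight $3^i$, and give the other basis vectors weight zero.

Multiply each structure constant of the product and the differential by $u^w$, where $w$ is the weight of the output minus the total weight of the inputs. For nonzero constants we have $w\ge0$. Those with $w=0$ are exactly the structure constants of $T\ltimes V$.
\end{proof}

\ssec{Proof of Theorem \ref{thm:existence}}

\sssec{}

Let $A$ be a semi-free algebra as in Proposition \ref{prop:twoterm}. We first replace its generic fibre by a finite dimensional algebra.

The algebra $A\otimes_QF$ is quasi-isomorphic to its truncation $\overline A=\tau_{\le1}(A\otimes_QF)$. Let $\fM\subset\overline A_0$ be the kernel of the augmentation. A power of $\fM$ kills $H(\overline A)$. By the Artin--Rees lemma, $d$ is injective on $\fM^n\overline A_1$ for large $n$. So $\fM^n\overline A_1+d(\fM^n\overline A_1)$ is an acyclic DG ideal.

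The quotient $T$ by this ideal is finite dimensional, local, concentrated in degrees $0$ and $1$, and quasi-isomorphic to $A\otimes_QF$. Its Euler characteristic is that of $\Hb(A)$, which is zero.

\sssec{}

Next we find a surjection $T'\to T$ from a finite dimensional local DG algebra in degrees $0$ and $1$ with $H_1(T')=0$.

Let $X$ be the direct sum of the maximal ideal of $T_0$, placed in degree zero, and the contractible complex $T_1\xrightarrow{1}T_1$, placed in degrees $1$ and $0$. It surjects onto the augmentation ideal of $T$. For large $n$, take
$$
T'=\tau_{\le1}\bigl(\Sym X/\Sym^{\ge n}X\bigr).
$$
In characteristic zero, symmetric powers commute with homology, so $H_1(T')=0$.

Put $D=H_0(T')$, let $V$ be the kernel of $T'\to T$, and let $V'=F^{\dim D}[1]$. Comparing Euler characteristics gives $\dim V_0-\dim V_1=\dim D$. Thus, as graded vector spaces,
$$
V\oplus V'\cong(F\oplus F[1])^v,\qquad v=\dim V_0.
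$$

\sssec{}

Since $m\ge2$, Proposition \ref{prop:cancel} applies to $C=Q\oplus Q[1]$. It gives an admissible complex $N$ with $H_1(N)\cong Q$ and $H_{\ge2}(N)=0$, and a $Y$-linear map $C\to N$ that is a quasi-isomorphism over $F$.

Replace $A$ by a semi-free model of $A\ltimes N^v$. It still satisfies the conclusion of Proposition \ref{prop:twoterm}, and its generic fibre is now quasi-isomorphic to $T\ltimes(V\oplus V')$. Let $P$ be the model attached to it in Section \ref{sssec:transfer}. Apply Lemma \ref{lem:deform} three times, using the following families in turn.

\begin{itemize}
\item The family of Lemma \ref{lem:Rees} for $T'\ltimes V'\to T$. It changes the generic fibre from $T\ltimes(V\oplus V')$ to $T'\ltimes V'$, which is quasi-isomorphic to $D\ltimes V'$.
\item The family of Lemma \ref{lem:Rees} for $D\otimes_F\Lambda_F(\eta)\to D$, where $|\eta|=1$. It changes $D\ltimes V'$ to $D\otimes_F\Lambda_F(\eta)$.
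\item The family $D\otimes_F\Lambda_F(\eta)$ with $d\eta=u$. Its fibres at nonzero values of $u$ are acyclic.
\end{itemize}

We obtain a model $P'$ such that $P'\otimes_QF$ is acyclic. By \eqref{eqn:model} and Lemma \ref{lem:depth}, $H_{>0}(P')=0$. So $P'$ is a free resolution of the finite $Q$-module
$$
R:=H_0(P').
$$

\sssec{}

The operation $m_2$ makes $R$ a commutative associative $Q$-algebra, at first without a unit. Modulo $\m^2$, the model $P'$ differs from $P$ only by a contractible summand. Hence there are isomorphisms of algebras
$$
R/\m^2R\cong H_0(A)/\m^2H_0(A),\qquad H(P'/\m P')\cong\Hb(A).
$$
In particular, $S=R/\m R\cong\Hb_0(A)$ is a local ring with residue field $k$.

Let $y\in R$ lift the unit of $S$. By Nakayama's lemma, multiplication by $y$ is a surjective endomorphism of the finite $Q$-module $R$, so it is bijective. The element $y'$ with $yy'=y$ is then a unit element of $R$. Since $R$ is finite over $Q$ and $S$ is local, $R$ is local. The augmentation of $A$ gives a $Q$-algebra map $R\to Q/\m^2$.

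Finally, $m_2:P'\otimes_QP'\to P'$ is a chain map lifting the product of $R$. It therefore induces the usual product on $\Tor^Q(k,R)=\Hb(R)$. We conclude that
$$
\Hb(R)\cong H(P'/\m P')\cong\Hb(A)\cong S\otimes_k\Lambda_k(z_1,\dots,z_r)
$$
as graded algebras. This proves Theorem \ref{thm:existence}, and with it Theorem \ref{thm:main}. \qed

\end{document}
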